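\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\Sch{\mathcal{S}}
\def\e{\mathbf{e}}
\def\Id{\mathrm{Id}}
\def\loc{\mathrm{loc}}
\def\vt{\vartheta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\begin{center}
{\Large\bf Well-posedness at and below the scaling regularity for the KdV and vortex filament equations: the real line case}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip0.5cm
\noindent{\bf Abstract.} A cascade from high to low frequencies stops the Cauchy theory of the KdV and KdV-Burgers equations at $H^{-1}(\R)$, half a derivative above scaling. We show that for KdV this obstruction is removed by adding one explicit quadratic term to the datum: the renormalized equation is globally well-posed in the scaling space $H^{-3/2}(\R)$. For the focusing modified KdV and cubic Schr\"odinger equations, written as flows of curves, our method goes past scaling and needs no smoothness at all. We prove that the vortex filament equation is globally well-posed on all rectifiable curves that straighten at infinity in an $L^2$ sense and do not retrace themselves. The last condition cannot be dropped. In particular, one-dimensional Schr\"odinger maps into the sphere are globally well-posed for large data in the critical space $H^{1/2}$.

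\section{Introduction and main results}
We consider the Korteweg-de Vries (KdV) equation on the real line,
\begin{equation}\label{kdv}
u_t+u_{xxx}=6uu_x ,
\end{equation}
and its focusing relatives, for real data that are too rough for the existing Cauchy theory.

Our starting point is the work of Molinet and Vento \cite{MV} on the KdV-Burgers equation. They showed that it is analytically well-posed in $H^{-1}(\R)$, and that for $s<-1$ a cascade from high to low frequencies destroys the continuity of the flow in $H^s(\R)$. They stressed the distance between $-1$ and the exponent $-3/2$ singled out by the scaling of \eqref{kdv}, and they predicted that KdV also breaks down at $-1$. This raises two questions. Is there a dynamics in the gap, hidden by the choice of unknown? And is the scaling exponent itself a true limit?

We use the following notion. Suppose an equation has a global flow on a class of smooth data which is dense in a metric space $X$. We call it \emph{globally well-posed in $X$} if this flow extends to a continuous map $\R\times X\to X$. The extension is then unique, and it is a group.

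For KdV, contraction arguments reach $H^{-3/4}$ \cite{KPV,CCT}. Molinet \cite{M} proved the prediction above, and Killip and Vi\c{s}an \cite{KV} proved global well-posedness in $H^{-1}$. Recently Chapouto, Correia and Ramos \cite{CCR} removed the bad interactions by a gauge transform. Their gauged equation is locally well-posed in some Fourier-Lebesgue spaces that scale below $H^{-1}$, but on the Sobolev scale their result needs $s>-3/4$.

We renormalize with the Miura-Gardner map, which has long been used at the $H^{-1}$ level \cite{KPST,BK,KKL}. For $\phi$ in the Schwartz class $\Sch$ put
$$v=(2+\partial_x)^{-1}\phi,\qquad \mathcal R\phi=\phi+v^2 .$$
If $v$ solves the Gardner equation
\begin{equation}\label{gardner}
v_t+v_{xxx}=6(v^2+2v)v_x,
\end{equation}
then $v_x+2v+v^2$ solves \eqref{kdv}. Equation \eqref{gardner} has a global flow on $\Sch$ \cite{Kato}, and $\mathcal R$ is injective on $\Sch$. So $\mathcal R$ conjugates KdV to a flow on $\Sch$, which we call the \emph{renormalized KdV flow}. Near the origin $\mathcal R$ is a diffeomorphism of $H^{-1}$, so every $H^{-1}$ datum is in its range after rescaling. Below $H^{-1}$ the counterterm diverges, since $\int v^2\sim\|\phi\|_{H^{-1}}^2$.

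For the focusing equations the right unknown is a curve $\gamma:\R\to\R^3$ with unit tangent $S=\gamma_x$. Given $\alpha,\beta\in\R$, consider
\begin{equation}\label{vfe}
\gamma_t=\alpha\,\gamma_x\times\gamma_{xx}-\beta\Big(\gamma_{xxx}+\tfrac32|\gamma_{xx}|^2\gamma_x\Big),
\end{equation}
see \cite{FM}. When $\alpha=0$ and the curve is planar, its curvature solves the focusing modified KdV equation \cite{GP}. When $(\alpha,\beta)=(1,0)$, this is the vortex filament equation, and $S$ is a Schr\"odinger map:
\begin{equation}\label{sm}
S_t=S\times S_{xx}.
\end{equation}
Hasimoto's transform \cite{H} turns \eqref{sm} into the focusing cubic Schr\"odinger equation (NLS). Call a unit speed curve \emph{regular} if $\gamma_{xx}\in\Sch$. Through this transform, the classical Schwartz theory of NLS and complex modified KdV gives a global flow of \eqref{vfe} on regular curves.

The scaling space is $\dot H^{1/2}$ for $S$, that is, $\dot H^{-1/2}$ for the curvature. Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} proved that NLS and modified KdV are globally well-posed in $H^s$ for $s>-1/2$. At $s=-1/2$, NLS exhibits norm inflation. Beyond this range, vortex filaments have been constructed from special data: a corner \cite{GRV}, its perturbations \cite{BV1}, and polygonal lines with decaying angles \cite{BV2}. For rough closed curves, Jerrard and Smets \cite{JS} built generalized solutions and proved weak-strong uniqueness. Critical well-posedness of Schr\"odinger maps is known for small data in dimension at least two \cite{BIKT}. We know of no such result in dimension one.

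Let us describe the phase space for \eqref{vfe}. Set
$$\|f\|_*^2=\int_\R\int_{|h|<1}|f(x+h)-f(x)|^2\,dh\,dx\sim\int\min(1,\xi^2)|\hat f(\xi)|^2d\xi .$$
Let $\Y$ be the set of Lipschitz curves with $|S|=1$ almost everywhere and $\|S\|_*<\infty$, with the distance
$$\sup_{|x|\le1}|\gamma(x)-\tilde\gamma(x)|+\|S-\tilde S\|_* .$$
The condition $\|S\|_*<\infty$ only restricts the curve at infinity. Following Hambly and Lyons \cite{HL}, we say that $\gamma$ is \emph{tree-like} on $[a,b]$ if there is a Lipschitz function $h\ge0$ with $h(a)=h(b)=0$ and
$$|\gamma(x)-\gamma(x')|\le h(x)+h(x')-2\min_{[x,x']}h,\qquad a\le x\le x'\le b .$$
Such a piece is a loop that comes back along its own track. We call $\gamma$ \emph{reduced} if it is tree-like on no interval with $a<b$, and we let $\X$ be the set of reduced curves in $\Y$. Every simple curve in $\Y$ belongs to $\X$.

Our proofs do not estimate differences of solutions, and they do not use the commuting flows of \cite{KV,HKV}. The Lax pair attaches to a solution a matrix $T(t,x;z)$ which is entire in the spectral parameter $z$. Conservation laws make these matrices a normal family. If $T$ and $T'$ are two limits issued from the same rough datum, their exponential growth cancels in $T'T^{-1}$, and a Liouville theorem gives $T'=T$. The last step is the classical uniqueness argument for Riemann-Hilbert problems. Entire matrices acting on Weyl functions are central in the work of Remling \cite{R} and Kotani \cite{Ko}. Our conserved quantities are versions of the transmission coefficient, close to those of \cite{KV} and to the entropy of Bessonov and Denisov \cite{BD}.

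The method needs a Lax pair, so we obtain nothing for KdV-Burgers itself below $H^{-1}$. As in \cite{KV}, rough solutions are defined as limits of smooth ones. We now state our results, of which Theorem \ref{thmcurve} is the main one.

\begin{theorem}\label{thmkdv}
The renormalized KdV flow is globally well-posed in $H^{-3/2}(\R)$, and its orbits are bounded. If $\phi_n\in\Sch$ converge to $\phi$ in $H^{-3/2}(\R)$, then the solutions of \eqref{kdv} with data $\mathcal R\phi_n$ converge in $L^1_\loc(\R;H^{-1}_\loc(\R))$ to a limit that depends only on $\phi$.
\end{theorem}

\begin{theorem}\label{thmcurve}
For all $\alpha,\beta\in\R$, equation \eqref{vfe} is globally well-posed in $\X$.
\end{theorem}

\begin{corollary}\label{cor}
Fix a unit vector $\e$.
\begin{enumerate}
\item If $\gamma(0)\in\X$ and $S(0)-\e\in L^2$, then $\|S(t)-\e\|_{L^2}$ is constant. On this class of data, $(t,S(0))\mapsto S(t)$ is continuous for the $L^2$ distance.
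\item Equation \eqref{sm} is globally well-posed in the set of all sphere-valued maps in $\e+H^{1/2}(\R)$. Its solutions satisfy $S_t=\partial_x(S\times S_x)$ in the sense of distributions.
\end{enumerate}
\end{corollary}

\begin{theorem}\label{thmill}
Let $(\alpha,\beta)=(1,0)$ and $t\ne0$. Let $\gamma_*\in\Y$ be a folded line, with tangent $-\e$ on $(0,1)$ and $\e$ elsewhere. The map $\gamma(0)\mapsto\gamma(t)$, defined on regular curves, has no limit in $\Y$ at $\gamma_*$.
\end{theorem}

\section{Ill-posedness}\label{secill}
We first introduce the objects attached to a curve. For $w\in\R^3$ let $[w]=\sum w_j\sigma_j$, where the $\sigma_j$ are the Pauli matrices. Thus $[w][w']=w\cdot w'+i[w\times w']$ and $\|[w]\|=|w|$. Matrix norms are operator norms. We write $y=\im z$ and $\C_+=\{y>0\}$.

For a $1$-Lipschitz curve $\gamma$, let $\Phi(x',x;z)$ be the propagator from $x$ to $x'$ of
\begin{equation}\label{laxx}
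\psi_x=iz[S]\psi .
\end{equation}
It is entire in $z$, has determinant one, and depends continuously on $\gamma$ for locally uniform convergence. Moreover
\begin{equation}\label{phi}
\Phi(\bar z)^*=\Phi(z)^{-1},\qquad \|\Phi(x',x;z)\|\le\exp\Big(|y|\int_x^{x'}|S|\Big)\quad(x\le x').
\end{equation}
In particular $\Phi$ is unitary for real $z$, and $\|\Phi(\bar z)\|=\|\Phi(z)\|$. For $I=[x,x']$ and $z\in\C_+$ put
$$\Theta(I;z)=e^{iz|I|}\Phi(x',x;z),\qquad\Lambda(I;z)=\|\Theta(I;z)\|\le1 .$$
The function $\Lambda$ is submultiplicative on adjacent intervals, so it decreases as $I$ grows. We define it on unbounded intervals as a limit, and set $\Lambda(z)=\Lambda(\R;z)$. We add the curve as a last argument when needed.

Let $\gamma$ be a regular solution of \eqref{vfe} and $\omega(z)=2\alpha z^2+4\beta z^3$. Comparing powers of $z$ shows that \eqref{laxx} is compatible with
\begin{equation}\label{laxt}
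\psi_t=i\big[z\gamma_t+2\beta z^2S\times S_x+\omega(z)S\big]\psi .
\end{equation}
Let $T(t,x;z)$ be the matrix solution of both equations with $T(0,0;z)=\Id$. It is entire, has determinant one and satisfies the first identity in \eqref{phi}. It gives back the curve by Sym's formula \cite{Sym}:
\begin{equation}\label{sym}
T(t,x;0)=\Id,\qquad\partial_zT(t,x;0)=i[\gamma(t,x)-\gamma(0,0)].
\end{equation}

We recall the Jost solutions \cite{FT}. Put $\zeta=zx+\omega(z)t$. For $z\in\C_+$ there are solutions $\psi_\pm$ of \eqref{laxx} and \eqref{laxt}, analytic in $z$, such that $e^{\mp i\zeta}\psi_\pm\to p_\pm$ as $x\to\pm\infty$. Here $p_\pm$ is a fixed unit eigenvector of $[S(\pm\infty)]$ with eigenvalue $\pm1$. Since $|\partial_x|\psi|^2|\le2y|\psi|^2$, both columns of
$$\mathsf J(t,x;z)=(e^{-i\zeta}\psi_+,\,e^{i\zeta}\psi_-)$$
have norm at most one. The Lax matrices are traceless, so $a(z)=\det\mathsf J$ does not depend on $(t,x)$. As $L\to\infty$, $\Theta([-L,L];z)$ tends to a matrix of rank at most one and of norm $|a(z)|$. Hence
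\begin{equation}\label{jost}
\Lambda(z;\gamma(t))=|a(z)|,\qquad T(t,x)=\mathsf J(t,x)\diag(e^{i\zeta},e^{-i\zeta})\,\mathsf J(0,0)^{-1},
\end{equation}
the second identity holding where $a\ne0$.

The proof of Theorem \ref{thmill} uses two facts from Section \ref{secspace} (Lemma \ref{lemtype} and Proposition \ref{propspace}).
\begin{enumerate}
\item For each $z$, $\Lambda(z)$ is continuous on $\Y$.
\item If a curve in $\Y$ has $\limsup_{\kappa\to\infty}\kappa^{-1}\log\Lambda(i\kappa)<0$, then $\Phi\equiv\Id$ across some interval $I$ of positive length.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thmill}]
Suppose the limit exists, and call it $\gamma_1$. Take regular solutions with $\gamma_n(0)\to\gamma_*$ and $S_n(0)=\e$ outside $[-2,2]$. A direct computation gives $\Lambda(z;\gamma_*)=e^{-2y}$. By \eqref{jost} and the first fact, $\Lambda(z;\gamma_1)=e^{-2y}$. By the second fact there is an interval $I$ of positive length with $\Lambda(I;z;\gamma_1)=e^{-y|I|}$ for all $z$.

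We now use the Galilean symmetry. For $c\in\R$ put
$$\tilde T_n(t,x;z)=T_n(t,x-4ct;c)^{-1}\,T_n(t,x-4ct;z+c).$$
Differentiating shows that $\tilde T_n$ is the matrix of another regular solution $\tilde\gamma_n$, with $\tilde\gamma_n(0,0)=\gamma_n(0,0)$ and with $[\tilde S_n]=T_n^{-1}[S_n]T_n$ evaluated at $(t,x-4ct;c)$. The propagator of $\gamma_*$ commutes with $[\e]$, and $\tilde S_n(0)$ is constant on each side of $[-2,2]$. Therefore $\tilde\gamma_n(0)\to\gamma_*$ in $\Y$, and so $\tilde\gamma_n(t)\to\gamma_1$.

Since $T_n(\cdot\,;c)$ is unitary, $\Lambda(I+4ct;z;\tilde\gamma_n(t))=\Lambda(I;z+c;\gamma_n(t))$. In the limit, $\Lambda(I+4ct;z;\gamma_1)=e^{-y|I|}$ for every $c$. Submultiplicativity then gives $\Lambda(z;\gamma_1)=0$, a contradiction.
\end{proof}

\section{Phase space}\label{secspace}
In this section we describe $\X$ and its topology by means of $\Lambda$.

We need some classical function theory \cite[Chapter 6]{RR}. A function $f\not\equiv0$ is of \emph{bounded type} in $\C_+$ if it is a quotient of bounded analytic functions. Its mean type
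$$\tau(f)=\limsup_{\kappa\to\infty}\kappa^{-1}\log|f(i\kappa)|$$
is then finite, and $\tau(fg)=\tau(f)+\tau(g)$. If $|f|\le1$, then $|f(z)|\le e^{\tau(f)y}$. Krein's theorem says that an entire function of bounded type in both half-planes has exponential type equal to the larger of its two mean types. Bernstein's inequality says that a function of exponential type $d$ with $|f|\le1$ on $\R$ satisfies $|f'|\le d$ on $\R$.

\begin{lemma}\label{lemmat}
For $2\times2$ matrices, $\|AB\|\|BC\|\le\|ABC\|\|B\|+|\det B|\,\|A\|\|C\|$.
\end{lemma}
\begin{proof}
Choose unit vectors with $|p^tABw|=\|AB\|$ and $|r^tBCq|=\|BC\|$. Apply the identity
$$(u^tBw)(r^tBw')-(u^tBw')(r^tBw)=\det B\,\det(u,r)\det(w,w')$$
with $u=A^tp$ and $w'=Cq$.
\end{proof}

Since $|\det\Theta(I;z)|=e^{-2y|I|}$, two applications of the lemma, with middle intervals $[L,2L]$ and $[-2L,-L]$, give
\begin{equation}\label{glue}
\Lambda(z)\ge\Lambda(I_-;z)\,\Lambda([-2L,2L];z)\,\Lambda(I_+;z)-2e^{-2yL},
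\end{equation}
where $I_\pm=\{\pm x\ge L\}$.

At $z=i\kappa$, the matrix $\Phi$ describes the development of the dilated curve in hyperbolic space. Hambly and Lyons \cite{HL} used this development to recover the length of a sufficiently smooth curve. We need such a statement with no smoothness.

\begin{lemma}\label{lemtype}
Let $\gamma$ have unit speed. If $\gamma$ is tree-like on $I$, then $\Phi\equiv\Id$ across $I$. If $\gamma$ is reduced, then $\limsup_{\kappa\to\infty}\kappa^{-1}\log\Lambda(I;i\kappa)=0$ for every bounded interval $I$.
\end{lemma}
\begin{proof}
By \cite{HL}, all iterated integrals of a Lipschitz tree-like path vanish. The Taylor coefficients of $\Phi-\Id$ are linear combinations of them. This proves the first claim.

Let $d(x,x')=\limsup\kappa^{-1}\log\|\Phi(x',x;i\kappa)\|$, which is the exponential type of $\Phi(x',x;\cdot)$. It is a pseudometric. By \eqref{phi}, and by Bernstein's inequality at $z=0$,
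$$|\gamma(x)-\gamma(x')|\le d(x,x')\le|x-x'| .$$
Lemma \ref{lemmat} and the additivity of mean types, applied to entries, give for any four points
$$d(x_1,x_3)+d(x_2,x_4)\le\max\{d(x_1,x_4)+d(x_2,x_3),\ d(x_1,x_2)+d(x_3,x_4)\}.$$
Fix $a$, and put $h=d(a,\cdot)$ and $(x|x')=\frac12(h(x)+h(x')-d(x,x'))$. The last inequality says that $(x|x'')\ge\min\{(x|x'),(x'|x'')\}$. Iterating it along finer and finer partitions of $[x,x']$ gives $(x|x')\ge\min_{[x,x']}h$. Hence
\begin{equation}\label{height}
|\gamma(x)-\gamma(x')|\le h(x)+h(x')-2\min_{[x,x']}h .
\end{equation}

Suppose that $h(x')\le h(x)$ for some $a\le x<x'$. Let $m=\min_{[x,x']}h$, which is attained at some $c'\in(x,x']$. Let $c$ be the last point of $[a,x]$ where $h=m$. Then $h\ge m$ on $[c,c']$, and \eqref{height} shows that $\gamma$ is tree-like there, with the function $h-m$.

So if $\gamma$ is reduced, $h$ increases on $[a,\infty)$, and \eqref{height} reads $|\gamma(x)-\gamma(x')|\le h(x')-h(x)$. Summing over partitions of $[a,b]$ gives $b-a\le h(b)=d(a,b)$, which is the second claim.
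\end{proof}

Next we compare $\Lambda$ with the oscillation of the tangent,
$$\Omega_\kappa(x)^2=\kappa^2\int_{|h|<1/\kappa}|S(x+h)-S(x)|^2dh .$$

\begin{lemma}\label{lemosc}
There are absolute constants $c_0,C>0$ with the following property. Let $\gamma$ have unit speed, let $I$ be an interval and $I'$ its $1/\kappa$-neighborhood. Then
\begin{equation}\label{lower}
\int_I\Omega_\kappa^2\le C\log\frac1{\Lambda(I';i\kappa)} .
\end{equation}
If $\int_{I'}\Omega_\kappa^2\le c_0$, then
\begin{equation}\label{upper}
\log\frac1{\Lambda(I;i\kappa)}\le C\int_I\Omega_\kappa^2 .
\end{equation}
\end{lemma}
\begin{proof}
By scaling and monotone limits we may assume that $\kappa=1$ and that $I$ is bounded. For a nonzero solution of $\psi_x=-[S]\psi$, define the unit vector $M$ by $M_j=-\psi^*\sigma_j\psi/|\psi|^2$. Then
$$M_x=2\big(S-(S\cdot M)M\big),\qquad 1-\partial_x\log|\psi|=1-S\cdot M=\tfrac12|S-M|^2 .$$
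So $\log(1/\Lambda(I;i))$ is the minimum of $\frac12\int_I|S-M|^2$ over the initial value of $M$. Take the minimizer for $I'$. As $|M_x|\le2|S-M|$, for $|h|<1$ we have $\|S(\cdot+h)-S\|_{L^2(I)}\le4\|S-M\|_{L^2(I')}$. This gives \eqref{lower}.

For \eqref{upper}, let $\bar S$ be the convolution of $S$ with a smooth probability density supported in $(-1,1)$. Then $|S-\bar S|+|\bar S_x|\le C\Omega_1$. Thus $1-|\bar S|$ is small in $H^1(I')$, and $|\bar S|\ge1/2$ on $I$ if $c_0$ is small. The unit vector $Q=\bar S/|\bar S|$ satisfies $|S-Q|+|Q_x|\le C\Omega_1$ on $I$.

Start $M$ from $Q$ at the left end of $I$. Put $D=1-M\cdot Q$ and $Q_\perp=Q-(M\cdot Q)M$, so that $|Q_\perp|^2=D(2-D)$. Since $Q\cdot Q_x=0$, we have $|M\cdot Q_x|\le|Q_\perp||Q_x|$. Therefore
$$D_x=-2|Q_\perp|^2-2(S-Q)\cdot Q_\perp-M\cdot Q_x\le-D(2-D)+C\Omega_1^2 .$$
This gives first $D\le Cc_0\le1$, and then $\int_ID\le C\int_I\Omega_1^2$. We conclude with $\frac12|S-M|^2\le|S-Q|^2+2D$.
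\end{proof}

\begin{proposition}\label{propspace}
\begin{enumerate}
\item A unit speed curve belongs to $\X$ if and only if
\begin{equation}\label{zero}
\limsup_{\kappa\to\infty}\kappa^{-1}\log\Lambda(i\kappa)=0 .
\end{equation}
\item For each $z\in\C_+$, $\Lambda(z)$ is continuous on $\Y$.
\item Let $\gamma_n,\gamma\in\Y$ with $\gamma_n\to\gamma$ locally uniformly. If $\Lambda(i\kappa;\gamma_n)\to\Lambda(i\kappa;\gamma)>0$ for some $\kappa\ge1$, then $\gamma_n\to\gamma$ in $\Y$.
\item Regular curves belong to $\X$ and are dense in $\Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with a remark. For any interval $I$ there is an analytic function $f$ on $\C_+$ with $|f|\le\Lambda(I;\cdot)$ and $|f(i)|=\Lambda(I;i)$. If $I$ is bounded, take $f=p^t\Theta q$ for suitable unit vectors $p,q$. In general, take a limit of such functions by Montel's theorem. If $\Lambda(I;i)\ge e^{-\eta}$, it follows that $\tau(f)\ge-\eta$. By the Schwarz-Pick lemma it also follows that $\Lambda(I;z)\ge1-C_z\eta$.

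1. Assume \eqref{zero}. Then $\Lambda(i\kappa)>0$ for some $\kappa\geq1$, so $\Omega_\kappa\in L^2$ by \eqref{lower}. An increment of length less than $1$ is a sum of $\lceil\kappa\rceil$ increments of length less than $1/\kappa$. Hence $\|S\|_*<\infty$. A tree-like piece $I$ would give $\Lambda(z)\le e^{-y|I|}$, so the curve is reduced.

Conversely let $\gamma\in\X$ and $0<\eta<1$. By \eqref{upper} we can choose $L\ge1$ with $\Lambda(I_\pm;i)\ge e^{-\eta}$. Let $f_\pm$ be given by the remark. By Lemma \ref{lemtype}, some entry $f_0$ of $\Theta([-2L,2L])$ has mean type zero. Now \eqref{glue} gives
$$\Lambda(i\kappa)\ge|f_-f_0f_+|(i\kappa)-2e^{-2\kappa L},\qquad \tau(f_-f_0f_+)\ge-2\eta>-2L.$$
So the upper limit in \eqref{zero} is at least $-2\eta$, for every $\eta$.

2. Let $\gamma_n\to\gamma$ in $\Y$. On bounded intervals $\Lambda$ converges, so $\limsup\Lambda(z;\gamma_n)\le\Lambda(z;\gamma)$. The tails of $\int\Omega_1^2$ are small uniformly in $n$. By \eqref{upper} and the remark, $\Lambda(I_\pm;z;\gamma_n)\to1$ as $L\to\infty$, uniformly in $n$. Then \eqref{glue} gives the opposite inequality for the lower limit.

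3. The $S_n$ converge weakly and $|S_n|=|S|=1$, so they converge in $L^2_\loc$. At $z=i\kappa$, submultiplicativity gives
$$\liminf_n\Lambda(I_\pm;\gamma_n)\ge\Lambda(\R;\gamma)/\Lambda([-L,L];\gamma),$$
and the right side tends to $1$ as $L\to\infty$. By \eqref{lower}, the tails of $\int\Omega_\kappa^2$ for $\gamma_n$ are uniformly small. The same then holds for $\int\Omega_1^2$. Hence $\|S_n-S\|_*\to0$.

4. A regular curve has $\|\Omega_\kappa\|_{L^2}\to0$, so \eqref{zero} follows from \eqref{upper}. Let $\gamma\in\Y$, and let $Q$ be as in the proof of Lemma \ref{lemosc}, which makes sense for large $|x|$. Replacing $S$ by the constant $Q(\pm L)$ on $I_\pm$ changes it by $o(1)$ in $\|\cdot\|_*$ as $L\to\infty$. On $[-L,L]$, approximate $S$ in $L^2$ by sphere-valued step functions. Finally, smooth the jumps along great circles.
\end{proof}

\section{Linear estimates}\label{seclin}
We turn to KdV, and estimate the linear system attached to a Schwartz solution $v$ of \eqref{gardner}. Put $q=1+v$. Define $V$, up to a constant, by $V_x=q$ and $V_t=-q_{xx}+2q^3-6q$. Let
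$$A=\begin{pmatrix}0&-e^{-2V}\\ e^{2V}&0\end{pmatrix}.$$
We have $A^2=-\Id$ and $A_t=\partial_x(6q^2A-6A-A_{xx})$. It follows that the equations
\begin{equation}\label{laxg}
\psi_x=zA\psi,\qquad\psi_t=\big((4z^3-6z+6zq^2)A-2z^2AA_x-zA_{xx}\big)\psi
\end{equation}
are compatible. We again write $T(t,x;z)$ for their matrix solution with $T(0,0;z)=\Id$. It is entire, real for real $z$, of determinant one, and equal to $\Id$ at $z=0$.

For $z\in\C_+$ let $R=\max(1,|z|)$, and let $k=\sqrt{z^2-1}$ with $\im k>0$. Then $y\le|k|\le2R$. Let $\psi^\pm$ be the Jost solutions of \eqref{laxg}, for which $e^V\psi_1^\pm$ and $e^{-V}\psi_2^\pm$ decay exponentially as $x\to\pm\infty$. Because
\begin{equation}\label{green}
\partial_x\im(\psi_1\bar\psi_2)=-y\big(e^{2V}|\psi_1|^2+e^{-2V}|\psi_2|^2\big),
\end{equation}
the Weyl functions $m_\pm=\pm\psi_1^\pm/\psi_2^\pm$ take values in $\C_+$. Write $m_+=ie^{\theta-2V}$ with $|\im\theta|<\pi/2$. Then
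\begin{equation}\label{ric}
\theta_x=2q-2iz\sinh\theta .
\end{equation}
Moreover $\vt=\theta-\theta_0$ is a Schwartz function of $x$, where
$$\sinh\theta_0=-i/z,\qquad\cosh\theta_0=k/z,\qquad \mu_0:=e^{\theta_0}=(k-i)/z .$$

Below, $N$ is a bound for $\|v\|_{H^{-1/2}}$. The letter $P$ stands for a quantity $C_N(R/y)^p$, where $C_N$ and the absolute exponent $p$ may grow from line to line. Put $g_R=2(\partial_x-R)^{-1}v$. Then $R\|g_R\|_{L^2}^2+\|g_R\|_{\dot H^{1/2}}^2\le CN^2$. Ozawa's inequality \cite{O} reads
$$\|g\|_{L^r}\le Cr^{1/2}\|g\|_{L^2}^{2/r}\|g\|_{\dot H^{1/2}}^{1-2/r},\qquad 2\le r<\infty .$$
Summing the exponential series, we get for every $c>0$
\begin{equation}\label{trud}
\int(e^{c|g_R|}-1)^2\le C_{c,N}\|g_R\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{lemric}
Let $g=g_R$ and $\mu=e^{\theta-g}$. Then
$$|\log|\mu||+|\log\re\mu|\le P,\qquad\int|\cosh\vt-1|\,dx\le P\|g\|_{L^2}^2\le P/R .$$
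\end{lemma}
\begin{proof}
By \eqref{ric}, $\mu_x=F(\mu)$, where
$$F(\mu)=(2-Rg)\mu-iz(e^g\mu^2-e^{-g}).$$
For $\re\mu>0$ put $H(\mu)=y(e^g|\mu|^2+e^{-g})/\re\mu$, so that $H\ge2y$. Then
\begin{equation}\label{reF}
\re F(\mu)/\re\mu=2\re(-ize^g\mu)+2-Rg-H(\mu).
\end{equation}
When $g=0$ we have $F(\mu_0)=0$, and \eqref{reF} becomes $y(|\mu_0|^2+1)/\re\mu_0=2\im k$. Thus $|\mu_0|+1/\re\mu_0\le P$. For general $g$ it follows that $|F(\mu_0)|\le PR(e^{|g|}-1)$.

Let $D=|\mu-\mu_0|^2/\re\mu$ and $\delta=D/(1+D)$. Note that $|\mu|+1/\re\mu\le P(1+D)$. Factoring $F(\mu)-F(\mu_0)$, and using \eqref{reF} at $\mu$ and at $\mu_0$, we find
$$D_x=D\big(H(\mu)+H(\mu_0)\big)+D\,\frac{\re F(\mu_0)}{\re\mu_0}+\frac{2\re\big(\overline{(\mu-\mu_0)}F(\mu_0)\big)}{\re\mu}.$$
The last two terms are bounded by $PR(e^{|g|}-1)\sqrt{D(1+D)}$. Divide by $1+D$, and use $H\ge2y$ and Young's inequality. This gives
$$\partial_x\log(1+D)\ge\tfrac12H(\mu)\delta-PR(e^{|g|}-1)^2 .$$
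Since $D\to0$ as $x\to+\infty$, integration and \eqref{trud} yield
$$\sup_x\log(1+D)+\int H(\mu)\delta\,dx\le PR\|g\|_{L^2}^2\le P .$$
The first claim follows. For the second, write
$$|\cosh\vt-1|=\frac{|e^g\mu-\mu_0|^2}{2e^g|\mu||\mu_0|}.$$
Where $D\ge1$, this is at most $P(e^g|\mu|+e^{-g}/|\mu|)\le PH(\mu)\delta/y$. Where $D\le1$, we have $|\mu|^{-1}\le P$ and $e^g|\mu-\mu_0|^2\le DH(\mu)/y$. There it is at most $PH(\mu)\delta/y+P(e^{|g|}-1)^2$. It remains to integrate.
\end{proof}

Now take $z=i\kappa$ with $\kappa\ge1$. Then $\theta$ is real, $|\theta_0|\le1$, and \eqref{ric} reads
\begin{equation}\label{realric}
2v=\vt_x-2\kappa f(\vt),\qquad f(\vt)=\sinh(\theta_0+\vt)-\sinh\theta_0 .
\end{equation}
Put $\rho=\cosh\vt-1$ and $E(\kappa)=\int\rho\,dx$. We have $\vt^2\le2\rho$ and $|f(\vt)|\le C(|\vt|+\rho)$. Lemma \ref{lemric} gives $\|\vt-g_\kappa\|_{L^\infty}\le C_N$ and $E(\kappa)\le C_N\|g_\kappa\|_{L^2}^2$.

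\begin{lemma}\label{lemap}
Let $\|v(0)\|_{H^{-1/2}}\le N$. Then $E(\kappa)$ is conserved. For all $t$, all dyadic $K\ge1$ and all $t_0>0$,
\begin{gather}
\int\frac{|\hat v(t,\xi)|^2}{K+|\xi|}\,d\xi\le C_N\int\frac{|\hat v(0,\xi)|^2}{K+|\xi|}\,d\xi,\label{apriori}\\
\int_{-t_0}^{t_0}\int\frac{\vt_x^2\cosh\vt}{\cosh^2x}\,dx\,dt\le\frac{C_{N,t_0}}\kappa .\label{smooth}
\end{gather}
If $V$ is normalized so that $Z:=2V-g_1$ vanishes at $(0,0)$, then $Z$ is bounded on each compact subset of $\R^2$, in terms of $N$ and of that set.
\end{lemma}
\begin{proof}
We first claim that
$$\theta_t+\theta_{xxx}-\tfrac12\theta_x^3-6(\kappa^2\sinh^2\theta-1)\theta_x=0 .$$
Indeed $q=\frac12\theta_x-\kappa\sinh\theta$. Applying $\frac12\partial_x-\kappa\cosh\theta$ to the left side gives $q_t+q_{xxx}-6(q^2-1)q_x$, which vanishes. This operator is injective on bounded functions, and the claim follows. For any function $b(\theta)$ with $b''=b$ we deduce
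\begin{equation}\label{cons}
(\partial_t+\partial_x^3)b(\theta)=\partial_x\big(\tfrac32b(\theta)\theta_x^2\big)+6(\kappa^2\sinh^2\theta-1)\partial_xb(\theta).
\end{equation}
With $b=\cosh(\theta-\theta_0)$ this is
$$\rho_t+\rho_{xxx}=\partial_x\big(\tfrac32\vt_x^2\cosh\vt+\Gamma\big),\qquad\Gamma=6\int_0^\vt\big(\kappa^2\sinh^2(\theta_0+r)-1\big)\sinh r\,dr .$$
So $E(\kappa)$ is conserved, and $\kappa E(\kappa)\le C_N$. Since $\Gamma\ge-6\rho$, integrating against $\tanh x$ gives \eqref{smooth}.

Let $\Pi_\kappa$ be the projection on frequencies $|\xi|\le\kappa$. Split $f(\vt)$ into an $L^2$ part and an $L^1$ part. By \eqref{realric},
$$\|\Pi_\kappa v(t)\|_{L^2}\le C\big(\kappa E(\kappa)^{1/2}+\kappa^{3/2}E(\kappa)\big).$$
Hence $\kappa^{-1}\|\Pi_\kappa v(t)\|_{L^2}^2\le C_N\kappa E(\kappa)\le C_N\kappa\|g_\kappa(0)\|_{L^2}^2$. Summing over dyadic $\kappa\ge K$ gives \eqref{apriori}.

Finally take $\kappa=1$ and $Y=V-\vt/2$. Then $Z-2Y$ is bounded and $Y_x=-\sinh\theta$. By \eqref{cons} with $b=\sinh$,
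$$Y_t=\partial_x^2\sinh\theta-\tfrac32\theta_x^2\sinh\theta-2\sinh^3\theta+6\sinh\theta .$$
There is no constant of integration, because both sides tend to $-4$ at infinity. By \eqref{trud} and \eqref{apriori}, $e^{3|\theta|}$ is bounded in $L^\infty_tL^1_\loc$. Together with \eqref{smooth}, this bounds the variation in time of $\int\chi Y\,dx$ for a bump function $\chi$. Since $Y_x$ is bounded in $L^\infty_t L^1_\loc$, the last claim follows.
\end{proof}

Keep this normalization of $V$, and put
$$\mathsf M(t,x;z)=\begin{pmatrix}m_+&-m_-\\1&1\end{pmatrix},\qquad\lambda_\pm=\frac{\psi_2^\pm(t,x)}{\psi_2^\pm(0,0)} .$$
Then
\begin{equation}\label{factor}
T(t,x)=\mathsf M(t,x)\diag(\lambda_+,\lambda_-)\,\mathsf M(0,0)^{-1}.
\end{equation}

\begin{proposition}\label{proplin}
Let $\|v(0)\|_{H^{-1/2}}\le N$, and let $(t,x)$ range over a compact set, on which the constant in $P$ may depend. Then each of the quantities
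$$|\log|m_\pm||,\quad|\log\im m_\pm|,\quad\log\|\mathsf M^{\pm1}\|,\quad\big|\log|\lambda_\pm|\pm\im(kx+4k^3t)\big|$$
is at most $P\sqrt{\log2R}$.
\end{proposition}
\begin{proof}
Put $g_R^-=2(\partial_x+R)^{-1}v$. The Cauchy-Schwarz inequality on the Fourier side gives
$$\|g_R-g_1\|_{L^\infty}+\|g_R^--g_1\|_{L^\infty}\le C_N\sqrt{\log2R}.$$
By Lemma \ref{lemap}, $|2V-g_R|+|2V-g_R^-|\le C\sqrt{\log2R}$. Since $m_+=i\mu e^{g_R-2V}$, Lemma \ref{lemric} gives the bounds on $m_+$.

Next, $m_-=ie^{\theta^--2V}$, where $x\mapsto-\theta^-(-x)$ is the function $\theta$ attached to $v(-\cdot)$. So the same argument, with $g_R^-$, gives the bounds on $m_-$. Those on $\mathsf M^{\pm1}$ follow from $\det\mathsf M=m_++m_-$.

For $\psi=\psi^+$, equation \eqref{laxg} gives $\frac12\partial_x\log(\psi_1\psi_2)=iz\cosh\theta$. Expanding $\cosh(\theta-\theta_0)$ and using \eqref{ric}, we obtain
$$iz\cosh\theta=ik+\frac{iz^2}k(\cosh\vt-1)-\frac ik\Big(v-\frac{\vt_x}2\Big).$$
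As $x\to+\infty$, \eqref{laxg} also gives $\frac12\partial_t\log(\psi_1\psi_2)\to4ik^3$, while $V_t\to-4$. Therefore, with $c(z)$ independent of $(t,x)$,
\begin{multline*}
\tfrac12\log(\psi_1\psi_2)=c(z)+i(kx+4k^3t)\\-\frac{iz^2}k\int_x^\infty(\cosh\vt-1)-\frac ik\Big(V-x+4t-\frac\vt2\Big).
\end{multline*}
We have $|z^2/k|\le R^2/y$ and $1/|k|\le R/y$. So by Lemma \ref{lemric} the last two terms are at most $P\sqrt{\log2R}$. Since $\psi_1\psi_2=m_+\psi_2^2$, the bound on $\lambda_+$ follows. Taking determinants in \eqref{factor} gives the bound on $\lambda_-$.
\end{proof}

\section{Uniqueness of the limit}\label{secuniq}
The two propositions of this section take the place of an estimate on differences. Both assume only weak convergence of the data. This will allow us to apply them backwards in time.

\begin{proposition}\label{propcurve}
Let $\gamma_n$ be regular solutions of \eqref{vfe} with $\gamma_n(0)\to\gamma_0$ locally uniformly. Assume that $\Lambda(\cdot\,;\gamma_n(0))$ converges pointwise on $\C_+$ to a function satisfying \eqref{zero}. Then $\gamma_n$ converges locally uniformly on $\R^2$, and the limit depends only on $\gamma_0$.
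\end{proposition}
\begin{proof}
Let $(t_n,x_n)\to(t,x)$ and $T_n=T_n(t_n,x_n;\cdot)$. By Montel's theorem we may pass to a subsequence along which $\mathsf J_n(0,0)\to\mathsf J_0$, $\mathsf J_n(t_n,x_n)\to\mathsf J_1$ and $a_n\to a$, locally uniformly in $\C_+$. By \eqref{jost} and the hypothesis, $a\not\equiv0$ and $\tau(a)=0$.

\medskip\noindent\emph{Compactness.} By \eqref{jost},
$$0\le\log\|T_n(z)\|\le\log2+|\im\zeta_n|+\log\frac1{|a_n(z)|},\qquad z\in\C_+ .$$
Given $r>0$, pick $\kappa>4r$ with $a(i\kappa)\ne0$. For $0<y<2r$, apply the Poisson-Jensen inequality at $i\kappa$, in the half-plane above height $y$. Since $|a_n|\le1$, it shows that $\int_{-2r}^{2r}\log(1/|a_n(s+iy)|)\,ds$ is bounded, uniformly in $y$ and in large $n$. Also $\|T_n(\bar z)\|=\|T_n(z)\|$. So the nonnegative subharmonic functions $\log\|T_n\|$ have bounded integrals over $\{|z|<2r\}$, and they are bounded on $\{|z|\le r\}$. Along a further subsequence $T_n$ converges to an entire function $T$, and in $\C_+$
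$$T=\mathsf J_1\diag(e^{i\zeta},e^{-i\zeta})\,\mathsf J_0^{-1}.$$

\medskip\noindent\emph{Uniqueness.} Let $T',\mathsf J_0',\mathsf J_1',a'$ be obtained in the same way from any other sequence with the same $\gamma_0$ and the same $(t,x)$. The first columns of $\mathsf J_0$ and $\mathsf J_0'$ are the values at $0$ of two solutions of \eqref{laxx} for $\gamma_0$, both bounded by $e^{-yx}$. Their Wronskian is constant and tends to zero at $+\infty$. So these columns are parallel, and the same holds for the second columns.

Where $aa'\ne0$ we thus have $\mathsf J_0'=\mathsf J_0\Delta$ with $\Delta$ diagonal. The columns of $\mathsf J'_0$ have norm at least $|a'|$, so $\|\Delta^{-1}\|\le1/|a'|$. Diagonal matrices commute, so the exponentials cancel:
$$U:=T'T^{-1}=\mathsf J_1'\,\Delta^{-1}\mathsf J_1^{-1},\qquad\|U\|\le\frac2{|aa'|}\quad\text{in }\C_+ .$$
The entries of the entire function $U$ are therefore of bounded type in $\C_+$, with mean type at most zero. The same holds in the lower half-plane, since $U(\bar z)^*=U(z)^{-1}$. By Krein's theorem $U$ has exponential type zero. It is unitary on $\R$, so it is constant by Bernstein's inequality. As $U(0)=\Id$, we get $T'=T$.

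Thus the whole sequence $T_n$ converges, to a limit that depends only on $\gamma_0$ and $(t,x)$. By \eqref{sym} the same is true of $\gamma_n(t_n,x_n)$. Since $(t_n,x_n)\to(t,x)$ was arbitrary, the convergence is locally uniform.
\end{proof}

For KdV we need a bound across the real axis. The next lemma is classical. Its proof is the argument of Hardy and Littlewood for small exponents.

\begin{lemma}\label{lemlev}
Let $W\ge0$ be continuous and subharmonic on $\C$, and let $p\ge1$. If $W(z)\le B(r/|y|)^p$ for $|z|<2r$, then $W\le C_pB$ for $|z|\le r$.
\end{lemma}
\begin{proof}
We may take $r=1$. With $\nu=1/(2p)$ we have $\int_{|z|<2}W^\nu\le CB^\nu$. Let $B_1=\sup_{|z|<2}(2-|z|)^{2/\nu}W(z)$. On the disc of center $z$ and radius $s=(2-|z|)/2$ we have $W\le B_1s^{-2/\nu}$. The mean value inequality then gives $W(z)\le CB_1^{1-\nu}B^\nu s^{-2/\nu}$. Hence $B_1\le C_pB_1^{1-\nu}B^\nu$.
\end{proof}

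We also need the following remark at a fixed time. Suppose that Schwartz functions $v_n$ converge weakly to $v$ in $H^{-1/2}$, and that $Z_n(0)$ converges. Then $g_{1,n}$ converges in $L^2_\loc$. Since $Z_x=2-g_1$, the $Z_n$ converge locally uniformly. By \eqref{trud}, $e^{\pm2V_n}$ converges in $L^1_\loc$ to $e^{\pm2V}$, where $V_x=1+v$.

Moreover, \emph{$m_{\pm,n}(x;z)$ converges to a limit that depends only on $V$.} Indeed, these numbers stay in a compact subset of $\C_+$, as in Proposition \ref{proplin}. By \eqref{green} and Fatou's lemma, any limit point gives a solution of $\psi_x=zA\psi$ with $e^V\psi_1$ and $e^{-V}\psi_2$ square integrable on the relevant half-line. Two such solutions have a constant and integrable Wronskian, so they are parallel.

\begin{proposition}\label{propgard}
Let $v_n$ be Schwartz solutions of \eqref{gardner} with $v_n(0)\rightharpoonup v_0$ weakly in $H^{-1/2}$, and let $t_n\to t$. Then $v_n(t_n)$ converges weakly in $H^{-1/2}$, and the limit depends only on $v_0$ and $t$.
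\end{proposition}
\begin{proof}
Fix $x$. By \eqref{factor}, Proposition \ref{proplin} and Lemma \ref{lemlev}, the entire functions $T_n(t_n,x;\cdot)$ are locally bounded. Let $T$ and $T'$ be limit points coming from two sequences with the same $v_0$ and $t$. By the remark, $\mathsf M_n(0,0)$ and $\mathsf M_n'(0,0)$ have the same limit.

Fix $z\in\C_+$ and pass to further subsequences in \eqref{factor}. We find that $U=T'T^{-1}$ has the form
$$U(z)=\mathsf M'\diag(\lambda_+'/\lambda_+,\ \lambda_-'/\lambda_-)\,\mathsf M^{-1},$$
where all factors obey the bounds of Proposition \ref{proplin}. The terms $\im(kx+4k^3t)$ cancel in the quotients, so $\log\|U(z)\|\le P\sqrt{\log2R}$. The same bound holds at $\bar z$. Lemma \ref{lemlev} gives $\log\|U(z)\|\le C\sqrt{\log(2+|z|)}$ on $\C$. Thus $U=o(|z|)$, and $U=U(0)=\Id$ by Liouville's theorem.

So $T_n(t_n,x;\cdot)$ converges for each $x$, to a limit determined by $v_0$ and $t$. The same is then true of
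$$\partial_zT_n(t_n,x;0)-\partial_zT_n(t_n,0;0)=\int_0^xA_n(t_n,x')\,dx' .$$
By Lemma \ref{lemap} and the remark, every subsequence has a further one along which $v_n(t_n)$ converges weakly and $e^{2V_n(t_n)}$ converges in $L^1_\loc$. The identity above determines the limit of $e^{2V_n(t_n)}$, and hence that of $v_n(t_n)$.
\end{proof}

\section{Well-posedness}
It remains to make the convergence strong. In both problems a conserved quantity is semicontinuous under weak limits. Running the flow backwards shows that none of it is lost.

In each case it suffices to prove the following. If smooth data converge strongly and $t_n\to t$, then the solutions at time $t_n$ converge strongly, to a limit that depends only on $t$ and on the limit datum. This limit defines the extended flow, and a diagonal argument gives its joint continuity.

\begin{proof}[Proof of Theorem \ref{thmcurve}]
Let $\gamma_n$ be regular solutions with $\gamma_n(0)\to\gamma_0$ in $\X$, and let $t_n\to t$. By Proposition \ref{propspace}, the hypotheses of Proposition \ref{propcurve} hold. So $\gamma_n(t_n)$ converges locally uniformly to a $1$-Lipschitz curve $\gamma_1$, which depends only on $\gamma_0$ and $t$.

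For a bounded interval $I$, \eqref{jost} gives
$$\Lambda(I;z;\gamma_1)=\lim_n\Lambda(I;z;\gamma_n(t_n))\ge\lim_n\Lambda(z;\gamma_n(0))=\Lambda(z;\gamma_0).$$
Since $\gamma_0$ satisfies \eqref{zero}, the bound in \eqref{phi} forces $\int_I|\partial_x\gamma_1|=|I|$. Thus $\gamma_1$ has unit speed and $\Lambda(\cdot\,;\gamma_1)\ge\Lambda(\cdot\,;\gamma_0)$. In particular $\gamma_1\in\X$.

Now take regular solutions with $\tilde\gamma_n(0)\to\gamma_1$ in $\X$. Proposition \ref{propcurve} applies both to $\tilde\gamma_n$ and to $\gamma_n(t_n+\cdot)$, with the same limit datum $\gamma_1$. Hence $\tilde\gamma_n(-t_n)\to\gamma_0$ locally uniformly. The argument just given then yields $\Lambda(\cdot\,;\gamma_0)\ge\Lambda(\cdot\,;\gamma_1)$.

So $\Lambda(\cdot\,;\gamma_n(t_n))\to\Lambda(\cdot\,;\gamma_1)$. By part 3 of Proposition \ref{propspace}, $\gamma_n(t_n)\to\gamma_1$ in $\X$. Note that we have also shown that the extended flow conserves $\Lambda$.
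\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
1. For regular solutions with $S-\e\in\Sch$, the quantity $\frac12\|S-\e\|_{L^2}^2=\int(1-S\cdot\e)$ is conserved, because $S_t=\partial_x\gamma_t$. Approximate $S(0)$ in $L^2$ by such data. They also converge in $\X$, and Fatou's lemma gives $\|S(t)-\e\|_{L^2}\le\|S(0)-\e\|_{L^2}$. Reversing time gives equality. Convergence in $L^2_\loc$ and convergence of the norms together give convergence in $L^2$.

2. Summing over dyadic $\kappa\ge K$, we have
\begin{equation}\label{half}
\sum_{\kappa\ge K}\|\Omega_\kappa\|_{L^2}^2\sim\int_\R\int_{|h|<1/K}\frac{|S(x+h)-S(x)|^2}{h^2}\,dh\,dx .
\end{equation}
On a compact set of data in $\e+H^{1/2}$, this tends to zero uniformly as $K\to\infty$. So \eqref{upper} applies with $I=\R$ for all large dyadic $\kappa$. Then \eqref{zero} holds, and the corresponding curves belong to $\X$.

By Lemma \ref{lemosc} and the conservation of $\Lambda$, we have $\|\Omega_\kappa(t)\|_{L^2}\le C\|\Omega_\kappa(0)\|_{L^2}$ for these $\kappa$ and all $t$. Hence \eqref{half} tends to zero uniformly along the orbits. With the $L^2$ continuity of part 1, this gives continuity in $H^{1/2}$.

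Finally, smooth sphere-valued maps are dense in this space \cite{BN}, and $S\mapsto S\times S_x$ is continuous from $H^{1/2}_\loc$ to distributions. So the equation passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmkdv}]
The operator $2+\partial_x$ is an isomorphism from $H^{-1/2}$ onto $H^{-3/2}$. So we must show that \eqref{gardner} is globally well-posed in $H^{-1/2}$. The orbits will be bounded by \eqref{apriori}.

We first extend $\vt$ and $E(\kappa)$ to $H^{-1/2}$, for fixed $\kappa\geq1$. Take two Schwartz functions $v,\tilde v$ of norm at most $N$. Put $G=g_\kappa-\tilde g_\kappa$ and $\varphi=\vt-\tilde\vt-G$. By \eqref{realric},
$$\varphi_x=-\kappa G+2\kappa w(\varphi+G),\qquad1\le w\le C_Ne^{|g_\kappa|+|\tilde g_\kappa|},$$
where $w$ is a difference quotient of $f$. Multiply by $\varphi$ and integrate. Using \eqref{trud}, we get
$$\int w\varphi^2\le\int wG^2\le C_{N,\kappa}\|v-\tilde v\|_{H^{-1/2}}^2 .$$
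So $v\mapsto\vt\in L^2$ is Lipschitz on bounded sets. By \eqref{trud} and Lemma \ref{lemric}, $\sinh\vt$ is bounded in $L^2\cap L^4$. Hence $\vt$, $f(\vt)\in L^2$ and $E(\kappa)$ extend continuously to $H^{-1/2}$, and \eqref{realric} persists.

If Schwartz functions $v_n$ converge only weakly to $v$, the remark before Proposition \ref{propgard} shows that $\vt_n=\log(m_{+,n}/i)+2V_n-\theta_0$ converges locally in measure. The limit depends only on $v$, so it is the function $\vt$ of $v$. Write $E[v]$ for $E(1)$. By Fatou's lemma, $E[v]\le\liminf E[v_n]$.

Now let $v_n$ be Schwartz solutions with $v_n(0)\to v_0$ strongly, and let $t_n\to t$. Let $v_1$ be the weak limit of $v_n(t_n)$ given by Proposition \ref{propgard}. Then $E[v_1]\le E[v_0]$. Take Schwartz solutions with $\tilde v_n(0)\to v_1$ strongly. Applying Proposition \ref{propgard} to $\tilde v_n$ and to $v_n(t_n+\cdot)$ gives $\tilde v_n(-t_n)\rightharpoonup v_0$. Hence $E[v_0]\le E[v_1]$, and so $E[v_n(t_n)]\to E[v_1]$.

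By Scheff\'e's lemma, $\rho_n(t_n)$ converges in $L^1$, where $\kappa=1$. It follows that $\vt_n(t_n)$ converges in $L^2$ and that $f(\vt_n(t_n))$ converges in $L^1+L^2$. By \eqref{realric}, $v_n(t_n)\to v_1$ in $H^{-1}$. By \eqref{apriori}, the high frequencies of $v_n(t_n)$ are uniformly small in $H^{-1/2}$. Therefore $v_n(t_n)\to v_1$ in $H^{-1/2}$, which proves well-posedness.

For the last assertion, use \eqref{realric} with $\kappa$ large. By \eqref{smooth}, $\partial_x\vt_n$ is $O(\kappa^{-1/2})$ in $L^2_\loc(\R^2)$, uniformly in $n$. For fixed $\kappa$, the sequence $f(\vt_n)$ converges in $L^2$, locally uniformly in time. So $v_n$ is a Cauchy sequence in $L^2_\loc(\R^2)$. Since $L^1\subset H^{-1}$, the KdV solutions $\partial_xv_n+2v_n+v_n^2$ converge in $L^1_\loc(\R;H^{-1}_\loc)$. Their limit is $v_x+2v+v^2$, where $v$ is the solution issued from $(2+\partial_x)^{-1}\phi$.
\end{proof}

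\end{document}
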